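# Finitely generated noetherian domains that are rational but not primitive

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over any algebraically closed field, including $\mathbb C$, we construct a finitely generated noetherian domain of Krull and global dimension two that has no faithful simple module, although the centre of its quotient ring consists of scalars. The same method embeds every countably generated noetherian domain in a finitely generated simple noetherian domain, and every countably generated Dedekind domain in a finitely generated simple Dedekind domain.

## Introduction

In dimension one, finitely generated noetherian algebras over $\mathbb C$ obey strong dichotomies. Goodearl and Stafford [**GS**] proved that a Dedekind domain of this kind is commutative or simple, and Small showed that a prime algebra of this kind with Krull dimension one is PI or primitive [**FS**, p. 251]. In higher dimensions one must allow for central variables, as $A_1(\mathbb C)[z]$ shows. The natural general form of the dichotomy is therefore that a finitely generated prime noetherian complex algebra $R$ should be primitive unless its Goldie quotient ring $Q(R)$ has a nonscalar central element. We show that this fails, and that it already fails in dimension two.

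Throughout, *noetherian* means left and right noetherian. A *Dedekind domain* is a nonartinian hereditary noetherian domain whose nonzero ideals are invertible. A prime ideal $P$ of a noetherian $K$-algebra $R$ is *rational* if the centre of $Q(R/P)$ is algebraic over $K$. When $R$ is finitely generated and $K$ is uncountable, one has
$$P \text{ locally closed in }\operatorname{Spec}R\ \Longrightarrow\ P\text{ primitive}\ \Longrightarrow\ P\text{ rational}.$$
For complex enveloping algebras, Dixmier [**Dx**] reversed the second implication and Moeglin [**Mo**] the first. Their equivalence has since been established for many other classes of algebras; see [**Be2**] for a survey. The first implication cannot be reversed in general [**Lo**, **BLLM**]. The converse of the second holds in the Poisson setting [**BLLM**], and we know of no earlier counterexample to it over an uncountable field.

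**Theorem 1.** *Let $K$ be an algebraically closed field. There is a noetherian domain $S$, generated as a $K$-algebra by five elements, with the following properties.*

(1) *The centre of $Q(S)$ is $K$.*

(2) *The nonzero prime ideals of $S$ form an infinite sequence $P_r=\pi_rS=S\pi_r$, and every nonzero ideal is a product of them. Each $S/P_r$ is a simple Dedekind domain.*

(3) *Every simple left or right $S$-module is killed by some $P_r$. Thus the zero ideal is rational but not primitive.*

(4) *The Krull and global dimensions of $S$ are both two.*

The content of the theorem lies in the uncountable case. Over the algebraic closure of a finite field, polycyclic group algebras have only finite dimensional simple modules [**Ro**], and they supply rational ideals that are not primitive. Over $\mathbb C$, Small's theorem shows that the dimension in (4) cannot be lowered. Note also that $S$ satisfies every requirement for a Dedekind domain except heredity.

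The main difficulty is to achieve finite generation while keeping the noetherian property over a large field. The method that overcomes it also proves a general embedding theorem.

**Theorem 2.** *Let $R$ be a noetherian domain that is countably generated over an algebraically closed field $K$. Then $R$ embeds in a simple noetherian domain $T$ with centre $K$, generated as a $K$-algebra by five elements, such that*
$$\operatorname{gldim}T\le \max\{1,\operatorname{gldim}R\}.$$
*In particular, if $R$ is hereditary, then $T$ is a simple Dedekind domain.*

So, on the simple side of the Goodearl–Stafford dichotomy, finite generation restricts subalgebras no more than countable generation does.

To prove the theorems we build a division algebra $D$ over a countable subfield $k$ of $K$, together with an automorphism $\sigma$. It is assembled from a string of amalgamated coproducts, whose relations put prescribed elements into the subalgebra generated by three $\sigma$-orbits. The rings $S$ and $T$ lie in skew Laurent rings of the form $(D\otimes_kK)[t^{\pm1};\sigma]$.

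Several of the ideas have earlier sources. Coproducts of division rings are due to Cohn [**Co**], who used them to embed countable division rings in ones that are finitely generated *as division rings*. Studying them through derivations and base field extension is Schofield's method [**Sc**, Chapters 10–12]. Lemma 3 is a variant of known homological criteria (compare [**Sc**, Chapter 12] and [**KS**]). The string of amalgams is modelled on Magnus's treatment of one-relator groups, and the sparse set in Lemma 5 on [**NN**]. The passage from prime factors to the whole ring under base extension, in the proof of Theorem 1, follows an idea of de Jong used in [**Be1**].

## Coproducts of division algebras

Fix an algebraically closed field $K$ and a countable algebraically closed subfield $k$. Division algebras and unadorned tensor products are over $k$, and $k$ acts centrally on all bimodules. Arguments given for modules on one side apply equally on the other.

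Write $A_L=A\otimes L$ for a field $L\supseteq k$. Since $k$ is algebraically closed, $A_L$ is a domain whenever $A$ is. If $B$ is a division algebra, then $B_L$ is noetherian for every finitely generated field $L$ over $k$, so $B_K$ is an Ore domain. Recall that over a hereditary noetherian domain torsionfree modules are flat and finitely generated torsion modules have finite length. We also use the following fact.

(†) If $A\subseteq A'$ is a flat extension of Ore domains and $M$ is a torsionfree $A$-module, then $M\otimes_AA'$ is torsionfree. Indeed, $M$ embeds in the flat module $M\otimes_AQ(A)$.

A free algebra $k\langle X\rangle$ is a fir (free ideal ring), as is the ring coproduct $B*_YG$ of two division algebras over a common division subalgebra. Universally inverting all full matrices over a fir gives a division ring, its universal field of fractions [**Co**, §§4.5, 5.3]. In these two cases we denote it by $k(\!\langle X\rangle\!)$, the *free field*, and by $B\circ_YG$.

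An iterated universal localization is a universal localization [**Sc**, Theorem 4.6], and only full matrices can become invertible over a division ring. Hence any division ring obtained from a fir by iterated universal localization is its universal field of fractions. For example,
$$k(\!\langle X\sqcup X'\rangle\!)=k(\!\langle X\rangle\!)\circ_kk(\!\langle X'\rangle\!).$$

For a division algebra $U$, let $\delta:U\to U\otimes U$ be the derivation $\delta u=u\otimes1-1\otimes u$. For a division subalgebra $B$, set
$$\Omega_U(B)=\ker(U\otimes U\to U\otimes_BU).$$
This $U$-bimodule is generated by the $\delta b$, where $b$ runs through any set generating $B$ as a division algebra. If $U\subseteq U'$, then $\Omega_{U'}(B)=U'\otimes_U\Omega_U(B)\otimes_UU'$. Relations among sums and intersections of these bimodules therefore do not depend on $U$, and we usually omit the subscript. We write $\langle\omega\rangle$ for the bimodule generated by $\omega$.

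Every right $U_K$-module $M$ has a presentation
$$0\to M\otimes_U\Omega(U)\to M\otimes U\to M\to0 \tag{A}$$
with free middle term. If $U=k(\!\langle X\rangle\!)$, then derivations from $k\langle X\rangle$ to $U$-bimodules extend uniquely to $U$, so $\Omega(U)$ is the free bimodule on $\delta X$. By (A), $U_K$ is then hereditary. It is also noetherian, because projective one-sided ideals of an Ore domain are finitely generated.

We say that division subalgebras $B,G\supseteq Y$ of $U$ are *free over $Y$* if the division subalgebra they generate is $B\circ_YG$.

**Lemma 3.** *$B$ and $G$ are free over $Y$ if and only if $\Omega(B)\cap\Omega(G)=\Omega(Y)$.*

*Proof.* We may assume that $B$ and $G$ generate $U$. For $\Lambda=B*_YG$ there is an exact Mayer–Vietoris sequence [**Dk**]
$$0\to\Lambda\otimes_Y\Lambda\to(\Lambda\otimes_B\Lambda)\oplus(\Lambda\otimes_G\Lambda)\to\Lambda\to0.$$
Applying $U\otimes_\Lambda-$ gives a free resolution of $U_\Lambda$, from which
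$$\operatorname{Tor}_1^\Lambda(U,U)\cong(\Omega(B)\cap\Omega(G))/\Omega(Y).$$
This group vanishes when $U$ is a universal localization of $\Lambda$ [**Sc**, Theorems 4.7 and 4.8].

Conversely, suppose that it vanishes but that some full $n\times n$ matrix $\alpha$ over $\Lambda$ is singular over $U$. Pick a nonzero row $u$ over $U$ with $u\alpha=0$, and let $P$ and $N$ be the kernel and image of $u:\Lambda^n\to U$. The free module $P$ contains $\alpha\Lambda^n$, so has rank at least $n$. Since $\Lambda$ is hereditary, $\operatorname{Tor}_1^\Lambda(N,U)\subseteq\operatorname{Tor}_1^\Lambda(U,U)=0$. Thus $P\otimes_\Lambda U$ embeds in the hyperplane of $U^n$ defined by $u$, which is impossible. So all full matrices become invertible over $U$. ∎

Call a $U$-bimodule $P$ *strongly torsionfree* if $M\otimes_UP$ and $P\otimes_UN$ are torsionfree $U_K$-modules for all right $U_K$-modules $M$ and left $U_K$-modules $N$. Free bimodules have this property. It passes to subbimodules, extensions and direct limits and, by (†), to $U'\otimes_UP\otimes_UU'$ for $U'\supseteq U$.

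A division subalgebra $B$ of $C$ is *isolated* if $\Omega_C(C)/\Omega_C(B)$ is strongly torsionfree. Isolation is transitive.

**Lemma 4.** *$B$ is isolated in $C$ if and only if the following equivalent conditions hold on both sides.*

(1) *If $M$ is a torsion $B_K$-submodule of a $C_K$-module $N$, then $M\otimes_BC\to N$ is injective.*

(2) *If $M$ is a finitely generated torsion $B_K$-module, then every submodule of $M\otimes_BC$ has the form $M'\otimes_BC$ with $M'\subseteq M$.*

*Proof.* The kernel of $N\otimes_BC\to N$ is $N\otimes_C(\Omega(C)/\Omega(B))$. By (†), the torsion submodule of $N\otimes_BC$ is induced from the $B_K$-torsion submodule of $N$. So (1) says exactly that these kernels are torsionfree.

To deduce (2), apply (1) to a factor module of $M\otimes_BC$ and the image of $M$ in it. Conversely, in (1) we may take $M$ finitely generated. By (2) the kernel is $M'\otimes_BC$, and $M'=0$ because $M$ embeds in $N$. ∎

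The next lemma provides infinitely many free variables inside a finitely generated algebra.

**Lemma 5.** *Let $F=k(\!\langle a,b\rangle\!)$ and $b_i=a^iba^{-i}$. The elements $b_{2^m}-b_1$, for $m\ge1$, freely generate a free field $H$ that is isolated in $F$.*

*Proof.* Let $F'$ be the free field on the $b_i$, with shift automorphism $\tau$. The quotient ring of $F'[a^{\pm1};\tau]$ is an iterated universal localization of $k\langle a,b\rangle$, so equals $F$.

Let $W$ be the linear span of the given elements. Each nonzero element of $W$ involves at least two $b_i$, and two distinct powers of $2$ are determined by their difference. Hence $W\cap\tau^iW=0$ for $i\ne0$. Any basis of $\sum kb_i$ freely generates $F'$. So $H$ is a free field on the given elements and, for $i\neq0$,
$$\Omega_{F'}(F')=\Omega(H)\oplus\Omega(\tau^iH)\oplus(\text{a free bimodule}).$$
In particular, $H$ is isolated in $F'$.

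We claim that no nonzero torsion $F'_K$-module $N$ is induced both from $H_K$ and from $(\tau^iH)_K$. If $N$ is induced from $H_K$, then $N\otimes_HF'\to N$ splits. So the extension class of (A) for $N$ has zero components in the second and third summands above. If $N$ is also induced from $(\tau^iH)_K$, the first component vanishes as well. Then $N$ is projective and torsion, hence zero.

Now let $M$ be a finitely generated torsion $H_K$-module. By Lemma 4, $M'=M\otimes_HF'$ has finite length and its composition factors are induced from $H_K$. By the claim, distinct summands of
$$M'\otimes_{F'}F'[a^{\pm1};\tau]=\bigoplus_iM'a^i$$
have no $F'_K$-composition factor in common. Every submodule is therefore the sum of its intersections with the summands. Being stable under $a^{\pm1}$, it is generated by a submodule of $M'$, hence by a submodule of $M$. This property survives Ore localization to $F_K$, and Lemma 4 applies. ∎

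**Proposition 6.** *Let $C=B\circ_YG$, and suppose that $B$ and $G$ are isolated in $C$. If $B_K$ and $G_K$ are noetherian, then so is $C_K$.*

*Proof.* Put $A=C_K$ and $Q=Q(A)$, and let $\mathcal X$ be the set of nonzero elements of $B_K\cup G_K$. Call an element of a right $A$-module *special* if some element of $\mathcal X$ kills it. Let $\mathcal S$ be the class of modules in which every nonzero subfactor has a nonzero special element. This class is closed under subfactors, extensions and directed unions. By Lemma 4, a module generated by one special element is noetherian and lies in $\mathcal S$.

By Lemma 3, each $A$-module $M$ fits in an exact sequence
$$0\to M\otimes_YC\to(M\otimes_BC)\oplus(M\otimes_GC)\to M\to0.$$
Suppose that $\mathcal X$ acts bijectively on an $A$-module $N$. Then $N$ is a vector space over the quotient rings of $B_K$, $G_K$ and $Y_K$, so it is injective over these three rings. The sequence therefore gives $\operatorname{Ext}_A^2(M,N)=0$ for all $M$.

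Let $I_1\subseteq I_2\subseteq\cdots$ be finitely generated right ideals with union $I$. Let $A'\subseteq Q$ be the ring generated by $A$ and $\mathcal X^{-1}$, and put $J_n=I_nA'$. We obtain $J_n$ from $I_n$ by iterating the operation $J\mapsto\sum_{c\in\mathcal X}Jc^{-1}A$, so $J_n/I_n\in\mathcal S$.

The module $\bigoplus_nQ$ is injective, and $\bigoplus_nJ_n$ has injective dimension at most one. Hence $\bigoplus_nQ/J_n$ is injective. The natural map from $I$ to this module extends to $A$, so its image lies in finitely many summands. Thus $I\subseteq J_n$ for some $n$, and $I/I_n\in\mathcal S$.

Write $A/I_n=M\otimes_LK$, where $L\subseteq K$ is finitely generated over $k$ and $M$ is a cyclic $C_L$-module. Since $M$ is noetherian, there is a chain $0=M_0\subset\dots\subset M_s\subseteq M$ such that each $M_i/M_{i-1}$ is generated by one element that is torsion over $B_L$ or $G_L$, while $M/M_s$ is torsionfree over both rings. By (†), $(M/M_s)\otimes_LK$ has no nonzero special element. So $I/I_n$ is contained in the noetherian module $M_s\otimes_LK$, and $I$ is finitely generated. ∎

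## Proof of Theorem 2

Rename the free generators of $H$ as $x$ and $y_n,z_n,w_n$ for $n\ge2$. All of them lie in $k\langle a^{\pm1},b\rangle$. Put $Y_1=k$ and $Y_n=k(\!\langle y_2,\dots,y_n\rangle\!)$.

Let $E$ be a countable division algebra with $E_K$ noetherian, and set
$$G=E\circ_kF,\qquad d=\max\{1,\operatorname{gldim}E_K\}.$$
Then $\Omega(G)=\Omega(E)\oplus\Omega(F)$. Both summands lie in $G\otimes G$, so $E$ and $F$ are isolated in $G$. Hence $H$ is isolated in $G$, and $G_K$ is noetherian by Proposition 6. By (A) we have $\operatorname{Tor}_i^{G_K}=\operatorname{Tor}_i^{E_K}\oplus\operatorname{Tor}_i^{F_K}$ for $i\ge2$, so $\operatorname{gldim}G_K\le d$.

We now construct a division algebra $D$ generated by copies $G_j$ of $G$, for $j\in\mathbb Z$. The copy of $g\in G$ in $G_j$ is written $g^{(j)}$. We let $D_{[i,j]}$ be the division subalgebra generated by $G_i,\dots,G_j$, and put
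$$D_{\le j}=\bigcup_iD_{[i,j]},\qquad\Omega_j=\Omega(G_j),\qquad\Omega_{[i,j]}=\Omega_i+\dots+\Omega_j.$$
The defining relations are
$$y_n^{(n)}=z_n^{(0)}+w_n^{(0)}x^{(n-1)}+d_n\qquad(n\ge2), \tag{B}$$
where $d_n\in D_{[1,n-1]}$. The middle term on the right will control the global dimension. Set
$$\theta_n=\delta z_n^{(0)}+(\delta w_n^{(0)})x^{(n-1)}.$$
Replacing any of the $\delta z_n^{(0)}$ by the corresponding $\theta_n$ turns the standard basis of $\Omega(H^{(0)})$ into another basis.

**Lemma 7.** *The elements $d_n\in D_{[1,n-1]}$ may be chosen successively and arbitrarily. For any such choices there is a countable division algebra $D$ as above, with an automorphism $\sigma:g^{(j)}\mapsto g^{(j+1)}$, in which* (B) *holds. Moreover, for $n\geq1$ we have $D_{[0,n]}=D_{[0,n-1]}\circ_{Y_n}G_n$ and*
$$\Omega_n\cap\Omega_{[0,n-1]}=\bigoplus_{m=2}^n\langle\delta y_m^{(n)}\rangle,\qquad \Omega_0\cap\Omega_{[1,n]}=\bigoplus_{m=2}^n\langle\theta_m\rangle. \tag{C}$$

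*Proof.* We construct $D_{[0,n]}$ and an isomorphism $\sigma:D_{[0,n-1]}\to D_{[1,n]}$ by induction, starting with $D_{[0,1]}=G\circ_kG$.

Let $n\ge2$. Since $Y_{n-1}^{(n-1)}\subseteq D_{[0,n-2]}$, its image $Y'$ under $\sigma$ is defined and lies in $D_{[1,n-1]}$. Choose $d_n$, and let $e\in D_{[0,n-1]}$ be the right side of (B). Then $\delta e\equiv\theta_n$ modulo $\Omega_{[1,n-1]}$. By the second formula of (C) for $n-1$, the bimodule $\langle\delta e\rangle$ is free on $\delta e$ and meets $\Omega_{[1,n-1]}$ in zero. By Lemma 3, $Y'$ and $e$ generate $Y'\circ_kk(e)$. We identify this algebra with $Y_n$, with $e$ corresponding to $y_n$, and define
$$D_{[0,n]}=D_{[0,n-1]}\circ_{Y_n}G.$$
Call the new factor $G_n$. Then (B) holds, and Lemma 3 gives the first formula of (C). Consequently
$$\Omega_{[1,n-1]}\cap\Omega_n=\Omega_{[1,n-1]}\cap\bigl(\Omega(Y')\oplus\langle\delta e\rangle\bigr)=\Omega(Y').$$
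So $D_{[1,n]}=D_{[1,n-1]}\circ_{Y_{n-1}}G_n$, and $\sigma$ extends as required.

For the second formula, note that $\theta_n\in\Omega_{[1,n]}$ by (B). Conversely, let $\xi_0=\xi+\xi_n$ with $\xi_0\in\Omega_0$, $\xi\in\Omega_{[1,n-1]}$ and $\xi_n\in\Omega_n$. The first formula puts $\xi_n$ in $\Omega_{[1,n-1]}+\langle\theta_n\rangle$. Thus $\xi_0\in(\Omega_0\cap\Omega_{[1,n-1]})+\langle\theta_n\rangle$, which completes the induction.

We now have an endomorphism $\sigma$ of $\bigcup_nD_{[0,n]}$. Take $D$ to be the direct limit along $\sigma$. ∎

**Corollary 8.** (1) *Each $D_{\le j}$ is isolated in $D$, and $D_K$ is noetherian.*

(2) *If $\Delta=\sigma(\Delta)$ is a division subalgebra of $D$ containing $x^{(0)}$, then $\Delta_K$ is noetherian and $\Delta_K[t^{\pm1};\sigma]$ is a simple noetherian domain with centre $K$.*

*Proof.* (1) By (C), each of $\Omega_{[0,n]}/\Omega_{[0,n-1]}$ and $\Omega_{[0,n]}/\Omega_{[1,n]}$ has a free subbimodule with factor induced from $\Omega_G(G)/\Omega_G(H)$. So both are strongly torsionfree. After shifting, it follows that $D_{[i,j]}$ is isolated in every larger $D_{[i',j']}$. Taking limits shows that $D_{[i,j]}$ and $D_{\le j}$ are isolated in $D$.

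By Proposition 6 and induction, each $(D_{[i,j]})_K$ is noetherian. Any nonzero $c\in D_K$ lies in one of these rings, so $D_K/cD_K$ is noetherian by Lemma 4. Hence $D_K$ is noetherian.

(2) The ring $\Delta_K$ is noetherian by faithful flatness. By (C), $\delta x^{(j)}$ freely generates a bimodule meeting $\Omega(D_{\le j-1})$ in zero. In particular $x^{(j)}\notin D_{\le j-1}$.

Suppose that $c\in D_{\le j-1}$ commutes with $x^{(j)}$. Applying $\delta$ gives $c\,\delta x^{(j)}=(\delta x^{(j)})c$, whence $c\otimes1=1\otimes c$ and $c\in k$. So $\Delta$ has centre $k$. If $\sigma^m$ were inner on $\Delta$ for some $m>0$, then $x^{(j+m)}\in D_{\le j}$ for large $j$, which is false. Thus $\Delta[t^{\pm1};\sigma]$ is simple [**GW**, Theorem 1.17] with centre $k$. Now tensor with $K$. ∎

**Proposition 9.** *The ring $T=D_K[t^{\pm1};\sigma]$ has global dimension at most $d$.*

*Proof.* Assume that $d<\infty$, put $A=D_K$, and write $tct^{-1}=\sigma(c)$. Let $M$ be a right and $N$ a left $T$-module. The standard sequence $0\to M\otimes_AT\to M\otimes_AT\to M\to0$ gives an exact sequence
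$$\operatorname{Tor}_{d+1}^A(M,N)\to\operatorname{Tor}_{d+1}^T(M,N)\to\operatorname{Tor}_d^A(M,N)\xrightarrow{1-\sigma_*}\operatorname{Tor}_d^A(M,N).$$
As $T$ is noetherian, it suffices to show that $\operatorname{gldim}A\le d$ and that $1-\sigma_*$ is injective.

For a $D$-bimodule $P$, write $[P]=M\otimes_AP_K\otimes_AN$. Put $X=M\otimes_KN$, and write $(m\otimes\nu)\cdot\omega=m\otimes\omega\otimes\nu$ for $\omega\in P$. On the bimodules below, $\sigma_*$ acts by $m\otimes\omega\otimes\nu\mapsto mt^{-1}\otimes\sigma(\omega)\otimes t\nu$. We need the following observation.

(‡) For arbitrary right and left $G_K$-modules $M'$ and $N'$, the map
$$\bigoplus_u M'\otimes_KN'\to M'\otimes_{G_K}\Omega_G(G)_K\otimes_{G_K}N',\qquad(\eta_u)\mapsto\sum_u\eta_u\cdot\delta u,$$
is injective, where $u$ runs through the free generators of $H$.

Indeed, $\Omega(F)$ is a summand of $\Omega(G)$, so we may replace $G$ by $F$. Then (‡) holds because $M'\otimes_F(\Omega(F)/\Omega(H))$ is torsionfree, hence flat, over the hereditary ring $F_K$.

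Let $\mathcal R$ be the kernel of the sum map $\bigoplus_j\Omega_j\to\Omega(D)$. Applying $\delta$ to (B) and expanding gives an element $\rho_n=(\rho_{n,0},\dots,\rho_{n,n})$ of $\mathcal R$ with
$$\rho_{n,0}=\theta_n,\qquad\rho_{n,n}=-\delta y_n^{(n)}.$$
Each $\rho_{n,l}$ is a sum of terms $c(\delta g^{(l)})c'$ with $g\in G$ and $c,c'\in D_{[0,n-1]}$.

By the first formula of (C), the last nonzero component of any element of $\mathcal R$ can be removed by subtracting a combination of shifts of the $\rho_n$, without enlarging the interval on which it is supported. So the $\sigma^j\rho_n$ generate $\mathcal R$. Inspecting last components shows that they form a basis and, by (‡), that $[\mathcal R]\to\bigoplus_j[\Omega_j]$ is injective. Thus in the exact sequence
$$0\to M\otimes_D\mathcal R\to\bigoplus_jM\otimes_D\Omega_j\to M\otimes_D\Omega(D)\to0$$
the first term is free, and exactness is preserved by $-\otimes_AN$. Together with (A), this yields
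$$\operatorname{Tor}_i^A(M,N)\cong\bigoplus_{j\in\mathbb Z}\operatorname{Tor}_i^{(G_j)_K}(M,N)\qquad(i\ge2).$$
This computation is valid for all $A$-modules, so $\operatorname{gldim}A\le d$. Since $\sigma_*$ shifts the summands, the proof is complete when $d\ge2$.

Now let $d=1$. Since $A$ is hereditary, replacing $N$ by its $A$-torsion submodule does not change $\operatorname{Tor}_1^A(M,N)$. So assume that $N$ is torsion over $A$. By (A), $\operatorname{Tor}_1^A(M,N)$ is contained in $[\Omega(D)]$, which is the cokernel of $[\mathcal R]\to\bigoplus_j[\Omega_j]$. The operator $1-\sigma_*$ is injective on $\bigoplus_j[\Omega_j]$. By the snake lemma, it is enough to prove injectivity of the induced map between the cokernels of $1-\sigma_*$, namely
$$\Phi:\bigoplus_{n\ge2}X\to[\Omega_0],\qquad(\eta_n)\mapsto\sum_n\sum_{l=0}^n\sigma_*^{-l}(\eta_n\cdot\rho_{n,l}).$$

Let $N_s$ be the $(D_{\le s})_K$-torsion submodule of $N$. These submodules increase with $s$, their union is $N$, and $tN_s=N_{s+1}$. By Corollary 8 and Lemma 4, $D\otimes_{D_{\le s}}N_s\to N$ is injective. Since $x^{(j)}\notin D_{\le s}$ for $j>s$, we get
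$$x^{(j)}N_s\cap N_s=0\qquad(j>s). \tag{D}$$

Take $(\eta_n)\ne0$, and put $\eta_n'=(1\otimes x^{(n-1)})\eta_n$. Consider the integers $s$ for which all $\eta_n$ and $\eta_n'$ lie in $M\otimes_KN_s$. By (D), any such $s$ satisfies $s\ge n-1\ge1$ whenever $\eta_n\ne0$. Choose the least such $s$. Then $N_{s-1}$ is a $(G_0)_K$-submodule, so we can project $[\Omega_0]$ onto
$$M\otimes_{G_K}\Omega_G(G)_K\otimes_{G_K}(N/N_{s-1}).$$
Every term of $\Phi((\eta_n))$ with $l\ge1$ maps to zero, because the coefficients in $D_{[0,n-1]}$ preserve $N_s$ when $\eta_n\neq0$, and $t^{-l}N_s\subseteq N_{s-1}$. What remains is the image of
$$\sum_n(\eta_n\cdot\delta z_n+\eta_n'\cdot\delta w_n).$$
This is nonzero by (‡) and the minimality of $s$. ∎

*Proof of Theorem 2.* Choose a countable $K$-basis of $R$ containing $1$, and take $k$ to contain its structure constants. Then $R=(R_0)_K$ for a countable $k$-algebra $R_0$, which is a noetherian domain by faithful flatness. Put $E=Q(R_0)$. The ring $E_K$ is an Ore localization of $R$, so it is noetherian and $\operatorname{gldim}E_K\le\operatorname{gldim}R$.

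Apply Lemma 7, using a diagonal enumeration to ensure that every element of $\bigcup_nD_{[1,n]}$ occurs as some $d_n$. Each element of $D$ has a shift in this union. By (B), $D$ is therefore generated as a $k$-algebra by the $\sigma$-orbits of $a$, $a^{-1}$ and $b$. Hence $T=D_K[t^{\pm1};\sigma]$ is generated over $K$ by $a^{\pm1},b,t^{\pm1}$. It contains $R$, and the remaining assertions follow from Corollary 8 and Proposition 9. ∎

## Proof of Theorem 1

To produce ideals, we carry valuations through the construction. All valuations are $\mathbb Z$-valued and trivial on $k$, and the trivial valuation is allowed.

Given a valuation $v$ on a division algebra $B$, adjoin a central indeterminate $h$ and extend $v$ to $B(h)$ by
$$v\Bigl(\sum b_ih^i\Bigr)=\min_i\,(v(b_i)+i).$$
Let $\mathcal O_B$ be the valuation ring of $B(h)$, and put $B^v=\mathcal O_B/h\mathcal O_B$. Sending $b$ to the residue of $bh^{-v(b)}$ identifies $B^v$ with the quotient ring of the associated graded ring $\operatorname{gr}B$. In particular, $B^v$ contains the residue division ring of $B$, and hence a copy of any trivially valued division subalgebra.

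**Lemma 10.** *Suppose that $B$ and $G$ carry valuations that are trivial on a common division subalgebra $Y$. Then $C=B\circ_YG$ has exactly one valuation $v$ that extends both and for which $B^v$ and $G^v$ are free over $Y$ in $C^v$. For this valuation, $C^v=B^v\circ_YG^v$.*

*Proof.* Put $U=B^v\circ_YG^v$ and $\Lambda=\mathcal O_B*_{Y[h]}\mathcal O_G$. Then $h$ is central and $\Lambda/h\Lambda=B^v*_YG^v$. Let $\Sigma$ be the set of all square matrices over $\Lambda$ that become invertible over $U$. The universal localization at such a set is a local ring [**Co**, §4.3], and here $\Lambda_\Sigma/h\Lambda_\Sigma=U$.

We make $\Lambda_\Sigma$ act on $U[[h]]$. Take a left $B^v$-basis of $U$, and form the $h$-adic completion of the free $\mathcal O_B$-module on it. A $Y$-linear section of the reduction map onto $U$ identifies this completion with $U[[h]]$ as a $Y[h]$-module. Doing the same for $G$ gives an action of $\Lambda$ on $U[[h]]$ that reduces to left multiplication on $U$. Matrices in $\Sigma$ act bijectively, since they do so modulo $h$. So the action extends to $\Lambda_\Sigma$.

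It follows that $h$ is not nilpotent in $\mathcal O=\Lambda_\Sigma/\bigcap_nh^n\Lambda_\Sigma$. Every nonzero element of $\mathcal O$ is a unit times a power of $h$. Thus $\mathcal O$ is a discrete valuation ring with residue ring $U$, containing $\mathcal O_B$ and $\mathcal O_G$. Let $C'$ be the division subalgebra of $Q(\mathcal O)$ generated by $B$ and $G$, with the restricted valuation $v$.

The group $k^\times$ acts on $\mathcal O$ and its quotient ring by scaling $h$ and fixing $C'$. The residue of $ch^{-v(c)}$, for $0\ne c\in C'$, is an eigenvector of weight $-v(c)$. Since $k$ is infinite, eigenvectors of distinct weights are independent, so $\operatorname{gr}C'\to U$ is injective. Its image contains $\operatorname{gr}B$ and $\operatorname{gr}G$, whence $(C')^v=U$.

To see that $C'=B\circ_YG$, take $0\ne\xi\in C'\otimes_YC'$. Because $Y$ is trivially valued, we can write $\xi=\sum c_i\otimes c_i'$ with all $c_i'\ne0$ and with the leading forms of the $c_i$ right independent over $Y$. Put $m=\min_i(v(c_i)+v(c_i'))$. The element
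$$\sum_ic_ih^{-v(c_i)}\otimes c_i'h^{v(c_i)-m}\in\mathcal O\otimes_{Y[h]}\mathcal O$$
has nonzero image in $U\otimes_YU$. By Lemma 3 it remains nonzero in $U\otimes_{B^v}U$ or in $U\otimes_{G^v}U$, say the former. It is then nonzero in $\mathcal O\otimes_{\mathcal O_B}\mathcal O$. By flatness this module embeds in $Q(\mathcal O)\otimes_{B(h)}Q(\mathcal O)$, where our element equals $h^{-m}\xi$. So $\xi$ has nonzero image in $C'\otimes_BC'$. This proves that $\Omega(B)\cap\Omega(G)=\Omega(Y)$, and Lemma 3 gives $C'=C$.

Finally, any valuation as in the statement gives a map $\Lambda\to\mathcal O_C$ that inverts $\Sigma$, and hence a map $\mathcal O\to\mathcal O_C$. This map fixes $h$ and sends units to units, so it preserves values. Its extension to quotient rings is the identity on $C$, which proves uniqueness. ∎

From now on, take $E=k(\!\langle\pi_1,\pi_2,\dots\rangle\!)$, so that $d=1$. For each $r\geq 1$, write $G=G'\circ_kk(\pi_r)$, where $G'$ is generated by $F$ and the other $\pi_s$. Lemma 10 combines the trivial valuation on $G'$ and the $\pi_r$-adic valuation into a valuation $v_r$ on $G$. Moreover $G^{v_r}\cong G$, by an isomorphism fixing $F$.

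**Lemma 11.** *The $d_n$ can be chosen, and the $v_r$ extended to $\sigma$-invariant valuations on $D$, so that the following hold.*

(1) *The ring $V=\{c\in D: v_r(c)\ge0\text{ for all }r\}$ is generated as a $k$-algebra by the $\sigma$-orbits of $a$, $a^{-1}$ and $b$.*

(2) *Each $(D^{v_r},\sigma)$ is the result of applying Lemma 7 to $G^{v_r}$ and the residues of the $d_n$.*

(3) *On any finitely generated division subalgebra of $D$, all but finitely many $v_r$ are trivial.*

*Proof.* We follow the induction in Lemma 7, always choosing $d_n$ with $v_r(d_n)\ge0$ for all $r$. Lemma 10 handles $D_{[0,1]}$. Fix $v=v_r$. Suppose that $v$ is defined on $D_{[0,n-1]}$ and is preserved by the partial shift, and that $D_{[0,n-1]}^v$ with the induced shift is the corresponding stage of the construction for $G^v$.

The images of $y_2,\dots,y_n$ in $D_{[0,n-1]}$ lie in the valuation ring. Their residues are the corresponding elements in the construction for $G^v$, so they freely generate a free field. Every full matrix over $k\langle y_2,\dots,y_n\rangle$ is therefore invertible over the valuation ring. Hence $Y_n$ lies in that ring and is trivially valued.

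Lemma 10 now extends $v$ to $D_{[0,n]}$, with $D_{[0,n]}^v=D_{[0,n-1]}^v\circ_{Y_n}G^v$. By the proof of Lemma 7 for $G^v$, the subalgebras $D_{[1,n-1]}^v$ and $G_n^v$ are free over $Y_{n-1}$. The uniqueness in Lemma 10 then shows that $\sigma:D_{[0,n-1]}\to D_{[1,n]}$ preserves $v$. Passing to the limit gives (2).

By diagonal enumeration we can arrange that every element of $V\cap\bigcup_nD_{[1,n]}$ occurs as some $d_n$. Since $V$ contains every copy of $F$, (1) follows from (B).

Property (3) is clear for $G$, so it suffices to show that it passes to each of our amalgams $C=B\circ_YG$. A finite subset of $C$ lies in the division algebra generated by finitely generated division subalgebras $B_1\subseteq B$ and $B_2\subseteq G$. As $Y$ is finitely generated, we may assume that both contain $Y$. For almost all $r$, the valuation $v_r$ is trivial on $B_1$ and $B_2$. By Lemma 3, these subalgebras are free over $Y$ both in $C$ and in $C^{v_r}$. By uniqueness in Lemma 10, $v_r$ is trivial on $B_1\circ_YB_2$. ∎

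*Proof of Theorem 1.* Identify $G$ with $G_0$, take $V$ from Lemma 11, and set
$$S=V_K[t^{\pm1};\sigma]\ \subseteq\ T=D_K[t^{\pm1};\sigma].$$
Then $S$ is a domain generated by $a^{\pm1},b,t^{\pm1}$. By Corollary 8 and Proposition 9, $T$ is a simple Dedekind domain with centre $K$.

*The ring $V$.* We have $v_r(\pi_r)=1$ and $v_s(\pi_r)=0$ for $s\neq r$. By Lemma 11(3), each nonzero $c\in V$ is a unit times a product of the $\pi_r$. Also
$$cV=Vc=\{c'\in D: v_r(c')\ge v_r(c)\text{ for all }r\}.$$
This ideal is $\sigma$-invariant, so $c$ is normal in $S$, and $T$ is the localization of $S$ at $V\smallsetminus\{0\}$.

Given nonzero $c,c'\in V\cap D_{\le j-1}$, put $e=c+c'x^{(j)}$. In each $D^{v_r}$, the element $x^{(j)}$ lies outside $(D_{\le j-1})^{v_r}$. So no cancellation occurs, and $v_r(e)=\min\{v_r(c),v_r(c')\}$ for all $r$. Thus $cV+c'V=eV$. Since the values of an element have finite sum, $V$ is a principal ideal domain.

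The valuation ring $O_r$ of $v_r$ in $D$ is the localization of $V$ at the elements of $v_r$-value zero. Hence $\Delta_r=V/\pi_rV$ is the residue division ring of $v_r$. It is a $\sigma$-stable subalgebra of $D^{v_r}$, so $(\Delta_r)_K$ is noetherian by Lemma 11(2) and Corollary 8.

*The ring $S$ is noetherian.* Let $I$ be a right ideal of $V_K$. Choose a finitely generated $I'\subseteq I$ with $I'D_K=ID_K$. Write $V_K/I'=M\otimes_LK$, where $L$ is finitely generated over $k$ and $M$ is a cyclic module over the noetherian ring $V_L$. The $V$-torsion submodule $M'$ of $M$ is finitely generated, so it is killed by a product of the $\pi_r$. Therefore $M'\otimes_LK$ has a finite filtration by finitely generated modules over the rings $(\Delta_r)_K$, and is noetherian. It contains $I/I'$, so $I$ is finitely generated. Thus $V_K$ and $S$ are noetherian.

*Parts (1) and (2).* Since $T$ is simple, the centre of $Q(S)=Q(T)$ is that of $T$, namely $K$.

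Put $P_r=\pi_rS$. By Corollary 8, $S/P_r=(\Delta_r)_K[t^{\pm1};\sigma]$ is a simple domain, and it is plainly not artinian. The division ring $D^{v_r}$ embeds in the ring of Laurent series $\sum_{i\ge i_0}c_i$ with $c_i\in\operatorname{gr}_iD$. Taking the term of degree zero gives a $\Delta_r$-bimodule projection $D^{v_r}\to\Delta_r$ that commutes with $\sigma$. So $S/P_r$ is a bimodule direct summand of $(D^{v_r})_K[t^{\pm1};\sigma]$. The latter ring is free over $S/P_r$, and is hereditary by Proposition 9. Hence $S/P_r$ is hereditary [**MR**, Theorem 7.2.8].

If $I$ is a nonzero ideal of $S$, then $IT$ is an ideal of $T$ [**MR**, Proposition 2.1.16], so $IT=T$ and $I$ contains a product of the $P_r$. Thus every nonzero prime ideal is one of the maximal ideals $P_r$. If $I$ is proper, then $I\subseteq P_r$ for some $r$, and $I=JP_r$ for the ideal $J=I\pi_r^{-1}$. Since $\bigcap_nP_r^n=0$, the ideal $J$ is strictly larger than $I$. Noetherian induction completes the proof of (2).

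*Part (3).* Suppose that $M$ is a simple right $S$-module not killed by any $P_r$. Each normal element $\pi_r$ then acts bijectively, so $M$ is a vector space over $D$.

Let $M_0$ be a nonzero cyclic $V_K$-submodule, and put $M_{[i,j]}=\sum_{l=i}^jM_0t^l$. Then $M$ is the union of the chain
$$0\subseteq M_{[0,0]}\subseteq M_{[0,1]}\subseteq M_{[-1,1]}\subseteq M_{[-1,2]}\subseteq\cdots.$$
Up to a twist by a power of $\sigma$, each factor has the form
$$M_0/(M_0\cap M_{[-n,-1]})\quad\text{or}\quad M_0/(M_0\cap M_{[1,n]})\qquad(n\ge0).$$
Since $M_0$ is noetherian, this list contains only finitely many modules. Their presentation matrices involve finitely many elements of $V$, which generate a division algebra $\Delta$. By Lemma 11(3), some $v_r$ is trivial on $\Delta$. Then $\sigma^l(\Delta)\subseteq O_r$ for all $l$.

Now apply the exact functor $-\otimes_VO_r$ to the chain. Each factor becomes a module induced from one of the division rings $\sigma^l(\Delta)$, and so becomes free over $O_r$. Hence $M\otimes_VO_r=M$ is a nonzero free $O_r$-module. This contradicts $M\pi_r=M$. The argument for left modules is the same.

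*Part (4).* A module killed by $P_r$ has flat dimension at most two over $S$, and hence so does every $V$-torsion $S$-module. If $I$ is a right ideal of $S$, then $IT$ is flat and $IT/I$ is $V$-torsion. So $I$ has flat dimension at most one, and $\operatorname{gldim}S\le2$.

For $0\ne c\in S$, the module $T/cT$ has finite length. So $S/cS$ has a finite filtration in which each factor $M$ is either killed by some $P_r$, or is $V$-torsionfree with $M\otimes_ST$ simple. Factors of the first kind have Krull dimension at most one.

Let $M$ be of the second kind. Each element of $M$ is killed by a nonzero element of $S$ and so, after cancelling powers of $\pi_r$, by an element outside $P_r$. Hence, for every submodule $M'$ of $M$, the $S/P_r$-module $M'/M'\pi_r$ is torsion and has finite length. Every proper factor of $M$ is killed by a product of the $\pi_r$, so it too has finite length. Thus $M$ has Krull dimension at most one, and $S$ has Krull dimension at most two.

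Finally, the domain $S$ has the nonartinian proper factor ring $S/P_1$. So neither of its dimensions is less than two. ∎

The quotient rings of all the algebras in Theorems 1 and 2 contain $Q(F_K)$, which is the free field of rank two over $K$. Elek [**El**] showed that amenability passes from a domain to its quotient ring and to division subalgebras of that ring, and that the complex free field is not amenable. So Theorem 2 also produces finitely generated simple complex Dedekind domains that are not amenable.

Our algebras contain $K\langle a,b\rangle$ and therefore have exponential growth. The method does not decide whether rational ideals must be primitive in finitely generated noetherian complex algebras of finite Gelfand–Kirillov dimension.
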